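\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The toric mirror conjecture for flag varieties]
{The toric mirror conjecture for flag varieties and the irreducibility of their quantum differential equations}
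\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the mirror conjecture of Batyrev, Ciocan-Fontanine, Kim and van Straten. Every solution of the quantum differential equations of a partial flag variety is an oscillatory integral over their torus, although this torus can miss whole components of the Peterson stratum. The result holds for every $G/P$ and comes from the irreducibility of these equations. In type $A$ we also decompose the entire quantum connection into irreducible summands.
\end{abstract}
\maketitle

\section{Introduction}

The quantum differential equations of a flag variety $G/P$ are the equations satisfied by its $J$-function. For $SL_n/B$, Givental \cite{Giv} solved them by oscillatory integrals $\int e^{\cF}\omega$, where $\cF$ is an explicit Laurent polynomial on a family of tori. Batyrev, Ciocan-Fontanine, Kim and van Straten extended his construction to $SL_n/P$, and conjectured that their integrals again give all of the solutions \cite[Conjecture 5.1.1]{BCKS}. For Grassmannians this `GBCKS' family is the one of Eguchi, Hori and Xiong \cite{EHX}. We do two things here. We prove the conjecture, along with its analogue in every Lie type, and we determine in type $A$ how much of the quantum cohomology the integrals account for.

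There was good reason to doubt the conjecture. Rietsch \cite{Rie:Pet} embedded the critical locus of $\cF$ in the Peterson variety and showed that entire irreducible components of the spectrum of quantum cohomology can lie outside it. So there are in general too few critical points to supply the cycles. Later work has changed the model in order to restore them. Rietsch \cite{Rie:gen} enlarged the torus to a Richardson variety. The mirror theorem for this larger family was developed for Grassmannians, quadrics and minuscule varieties in \cite{MR,PRW,LT}, and was proved for all $G/P$ by Chow \cite{Chow:D}. Chen and Kalashnikov \cite{CK} recover the missing points for Grassmannians by adding parameters, and Tarasov and Varchenko \cite{TV} obtain all solutions in type $A$ from a different, hypergeometric model.

Chow's theorem implies that the GBCKS integrals are solutions. We show in Theorem~\ref{t:mirror} that they are all of the solutions, when arbitrary rapid decay cycles in the torus are used. The reason is that the quantum differential equations of any $G/P$ form an \emph{irreducible} system, which cannot lose a part on restriction to an open subset of the mirror. Irreducibility is deduced from Chow's theorem and from a statement about Laurent polynomials that needs no nondegeneracy hypothesis, Proposition~\ref{p:simple}. Behind it is the classical principle that the Hodge structure generated by the holomorphic top forms is a birational invariant.

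The same irreducibility has a consequence for the complete intersections that motivated \cite{BCKS}. In Section~\ref{s:CI} we show that the quantum differential equations of a Calabi--Yau complete intersection in $G/P$ are, up to the mirror transformation, exactly the equations satisfied by its main period.

We then turn to the number of solutions in type $A$. It is at most $\dim H^*(SL_n/P)$, and one might expect it to be much smaller, since divisors need not generate the quantum cohomology ring. Suppose that $SL_n/P$ parameterizes flags of dimensions $n_1<\dots<n_k$ with $k\ge2$. Theorem~\ref{t:typeA} shows that the GBCKS integrals span a space of dimension
\[
\begin{cases}
\dim H^*(SL_n/P)-1&\text{if $n_1,\dots,n_k$ and $n$ are all even,}\\
\dim H^*(SL_n/P)&\text{otherwise.}
\end{cases}
\]
Thus the torus computes the whole quantum connection, apart from at most one class. That class is the class of the quaternionic flag manifold. The case $k=1$ of the decomposition is essentially known, by the quantum Satake principle \cite{BCK,GM} and work of Katz \cite{Katz}. We do not determine the decomposition outside type $A$.

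\section{Notation}

Let $G$ be a simple, simply connected complex algebraic group and $P\neq G$ a parabolic subgroup. Put $X=G/P$ and $N=\dim X$. We grade $H=H^*(X,\C)$ so that divisors have degree $1$. Let $D_1,\dots,D_k$ be the Schubert divisor classes. Then $c_1=c_1(X)=\sum r_jD_j$ with all $r_j\ge2$. Curve classes are written $d=\sum d_je_j$, where $d_j=D_j\cdot d$.

Let $S=(\C^*)^k$, with coordinates $q_1,\dots,q_k$, and let $\theta_j=q_j\,\partial/\partial q_j$. The ring of algebraic differential operators on $S$ is denoted by $\cD$.

For $G=SL_n$ the points of $X$ are flags $F_1\subset\dots\subset F_k\subset\C^n$ with $\dim F_j=n_j$, and we also write $F_j$ for the tautological bundles. Set $n_0=0$, $n_{k+1}=n$ and $l_j=n_j-n_{j-1}$. Then $r_j=l_j+l_{j+1}$.

\section{The quantum differential equations of $G/P$}

We refer to \cite[Chapter 10]{CoxKatz} for this section. Quantum multiplication by a divisor is given by
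\begin{equation}\label{e:chev}
D_j*\alpha=D_j\alpha+\sum_{d\ne0}d_j\,q^d\,Q_d\alpha ,
\end{equation}
where $Q_d=(ev_2)_*ev_1^*$ is defined by the space of stable maps $\overline M_{0,2}(X,d)$. The operator $Q_d$ has degree $1-c_1\cdot d$ and is self-adjoint for the Poincar\'e pairing.

\begin{defn}
The \emph{quantum connection} is the $\cD$-module $\cQ=H\otimes\C[S]$ on which $\theta_j$ acts by $\theta_j+D_j*$. \emph{Givental's module} is the submodule $\cG=\cD\cdot1$. The \emph{quantum differential equations} are the operators in $\cD$ that annihilate $1\in\cQ$.
\end{defn}

These are also the operators that annihilate the $J$-function
\[
J=\sum_d J_d\,q^{d+D},\qquad J_d\in H,\quad J_0=1,\quad q^D=\exp\Big(\sum D_j\log q_j\Big).
\]
The components of $J$ span the space of solutions, whose dimension is the rank of $\cG$. The degree zero component $J^0=\sum J^0_dq^d$ is the \emph{quantum period}. We have set Givental's parameter $z$ equal to $1$. It is restored by substituting $q_j/z^{r_j}$ for $q_j$.

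\section{Mirror families and the mirror conjecture}

\subsection{}
Let $Z=(\C^*)^N\times S$, with coordinates $x_1,\dots,x_N$ on the first factor, and put $\omega=d\log x_1\wedge\dots\wedge d\log x_N$.

\begin{defn}
A Laurent polynomial $\cF\in\C[Z]$ is \emph{admissible} if
\begin{enumerate}
\item[(a)] its Newton polytope in the variables $x_i$ has $0$ in its interior, and
\item[(b)] it is homogeneous of degree $1$ when $\deg q_j=r_j$ and the $x_i$ are given suitable integer degrees $w_i$.
\end{enumerate}
\end{defn}

Suppose that $U$ is an irreducible affine variety, smooth over $S$, which contains $Z$ as an open subset over $S$ and to which $\cF$ and $\omega$ extend regularly. We call $U$ an \emph{extension} of $(Z,\cF)$. Its twisted de Rham cohomology
\[
\cH(U)=\Omega^N_{U/S}\big/(d+d\cF\wedge)\,\Omega^{N-1}_{U/S}
\]
is a $\cD$-module under the Gauss--Manin connection, and the restriction map $\cH(U)\to\cH(Z)$ is $\cD$-linear.

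\subsection{}
Rietsch's mirror \cite{Rie:gen} is a family $\check X\to S$ of $N$-dimensional open Richardson varieties for the Langlands dual group, with a regular function $\cF$ and a relative volume form $\omega$. Setting $\hbar=1$ and the equivariant parameters equal to $0$ in \cite[Theorem 1.2]{Chow:D} gives the following.

\begin{thm}[Chow]\label{t:chow}
There is an isomorphism of $\cD$-modules $\cH(\check X)\cong\cQ$ that takes $[\omega]$ to $1$.
\end{thm}

By a \emph{torus chart} we mean an admissible pair $(Z,\cF)$ of which $\check X$ is an extension, up to a constant factor in $\omega$.

Torus charts exist in every type. Each reduced word for $w_Pw_0$ gives an open torus in $\check X$ on which $\omega$ is the logarithmic form up to sign. On it $\cF$ is homogeneous, and is the sum of the coordinates and of a Laurent polynomial with positive coefficients. See \cite[Section 6]{LT} and \cite[Section 4]{Chow:G}. For $q=1$ this function has a critical point $x\in\R^N_{>0}$, by \cite{LR} and \cite[Section 5]{Chow:G}. If $\cF(x,1)=\sum b_mx^m$, the critical point equation $\sum b_mx^m\,m=0$ is a strictly positive relation among the exponents. These span $\R^N$, so (a) holds.

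\subsection{}
We recall the GBCKS family. Place a dot at each entry of an $n\times n$ matrix that lies below the diagonal blocks of sizes $l_1,\dots,l_{k+1}$, and a star at the lower left corner of each block. Join neighboring vertices by arrows pointing up or to the left. Attach a variable $x_v$ to each dot $v$, and the value $q_j\cdots q_k$ to the $j$-th star. Then
\[
\cF=\sum_{\text{arrows }v\to v'}x_{v'}/x_v .
\]
This function is homogeneous and has a positive critical point by \cite[Theorem 10.2]{Rie:Pet}, so it is admissible.

It is also a torus chart, namely the open Deodhar stratum of $\check X$; see \cite[Section~7]{Rie:Pet} and \cite{Rie:gen}, where $\omega$ is defined as the logarithmic form of this stratum. For the reader's convenience we recall how the functions match. At the point of $\check X$ given by a matrix $g=u\dot w_P$, with $u$ upper unitriangular, Rietsch's function is
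\[
\sum_i u_{i,i+1}+\sum_{r=1}^{n-1}\hat q_r\,\Delta_r'(g)/\Delta_r(g).
\]
Here $\hat q_{n_j}=q_j$, and $\hat q_r=1$ for the other $r$. The minors $\Delta_r$ and $\Delta'_r$ use the first $n-r$ rows and the columns $r+1,\dots,n$ and $r,r+2,\dots,n$ respectively. For the factorized matrix $g$ of \cite[Section~7.1]{Rie:Pet} the first sum is the sum of the vertical arrows. The minor $\Delta_r$ is a monomial, and expanding $\Delta'_r$ turns the $r$-th term into the sum of the horizontal arrows from column $r+1$ to column $r$.

\subsection{}\label{s:cycles}
A \emph{rapid decay cycle} in the fiber $Z_q$ is an $N$-cycle, possibly noncompact, along whose ends $e^{\cF}$ decreases rapidly. We use complex coefficients. Integration is a perfect pairing between the homology of such cycles and the twisted de Rham cohomology of $Z_q$ \cite{Hien}. Over a dense Zariski open subset $S^\circ\subset S$ the homology groups form a local system, $\cH(Z)$ is a vector bundle, and the pairing is flat; compare \cite{HR}. A \emph{family of cycles} $\Gamma$ is a local section of this local system.

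\begin{thm}\label{t:mirror}
Let $X=G/P$ be any flag variety and let $(Z,\cF)$ be a torus chart, for instance the GBCKS family if $G=SL_n$.
\begin{enumerate}
\item Givental's module $\cG$ is a simple $\cD$-module.
\item The restriction map $\cQ\cong\cH(\check X)\to\cH(Z)$ is injective on $\cG$.
\item Near any point of $S^\circ$, the solutions of the quantum differential equations of $X$ are exactly the integrals
\[
\int_{\Gamma_q}e^{\cF}\omega
\]
over families of rapid decay cycles $\Gamma_q\subset Z_q$.
\end{enumerate}
\end{thm}

Part (3) is the conjecture of \cite{BCKS}, in the form stated in \cite[Section 6]{Rie:Pet}.

\section{Proof of Theorem~\ref{t:mirror}}

The main step does not involve flag varieties.

\begin{prop}\label{p:simple}
Let $\cF$ be admissible and let $U$ be any extension of $(Z,\cF)$. Then $\cD\cdot[\omega]\subset\cH(U)$ is a simple $\cD$-module, and it maps injectively to $\cH(Z)$.
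\end{prop}

\subsection{}
Let $B=\C\times S$, with coordinates $(u,q)$. By resolution of singularities, $U$ is a dense open subset of a smooth variety $Y$ on which $(\cF,q)$ extends to a projective morphism $\phi:Y\to B$. Put $\Omega=\omega\wedge d\log q_1\wedge\dots\wedge d\log q_k$.

\begin{lem}\label{l:regular}
The form $\Omega$ is regular on $Y$.
\end{lem}

\begin{proof}
Suppose that $\Omega$ has a pole along a prime divisor $E\subset Y$, and let $v=\operatorname{ord}_E$. Then $v$ does not vanish on all monomials in $(x,q)$. Choose a basis $y_0,y_1,\dots$ of the group of monomials with $v(y_0)\ne0$ and $v(y_i)=0$ for $i>0$. The pole is simple, with residue
\[
\pm v(y_0)\bigwedge_{i>0}d\log y_i|_E .
\]
Since this is nonzero, the functions $y_i|_E$ with $i>0$ are algebraically independent. It follows that the value of $v$ on a Laurent polynomial is the minimum of its values on the monomials that occur.

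The $q_j$ are units on $Y$, so $v(x^mq^d)$ is a nonzero linear function of $m$. Condition~(a) now gives $v(\cF)<0$. This is impossible because $\cF$ is regular on $Y$.
\end{proof}

\subsection{}
Let $B^\circ\subset B$ be a dense open subset over which $\phi$ is smooth, and let $\cV$ be the flat bundle on $B^\circ$ with fibers $H^{N-1}(\phi^{-1}(b),\C)$. By Lemma~\ref{l:regular} the form $\sigma=\omega/d\cF$ is holomorphic on the fibers, so it is a section of $\cV^{N-1,0}$.

By Deligne's semisimplicity theorem \cite[Proposition 1.13]{Del} we can write $\cV=\bigoplus\cV_i$, where each $\cV_i$ is an irreducible flat subbundle and a complex subvariation of Hodge structure. By taking successive orthogonal complements we may assume that the sum is orthogonal for the Hodge metric.

\begin{lem}\label{l:one}
The section $\sigma$ lies in a single summand $\cV_i$.
\end{lem}

\begin{proof}
Write $\sigma=\sum\sigma_i$. Each $\sigma_i$ is a holomorphic section of $\cV^{N-1,0}$, and $\|\sigma_i\|\le\|\sigma\|$ for the $L^2$ norm on the fibers. Fix a general $q\in S$. Then $d\cF\wedge\sigma_i=h\,\omega$ for a function $h$ on $Z_q$ that is holomorphic away from finitely many fibers of $\cF$. Fubini's theorem gives
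\begin{equation}\label{e:L2}
\int_{|\cF|\le\lambda}|h|^2\,|\omega\wedge\bar\omega|\ \le\ \int_{|\cF|\le\lambda}|\omega\wedge\bar\omega| .
\end{equation}

The right hand side is finite and is $O(\log^N\lambda)$. To see this, take a smooth compactification of $Y_q$ on which $\cF$ is a morphism to $\mathbb P^1$ and $\cF^{-1}(\infty)$ has normal crossings. The form $\omega$ has at most simple poles, and by Lemma~\ref{l:regular} they lie in $\cF^{-1}(\infty)$. Near this divisor $1/\cF$ is a unit times a monomial in local coordinates. The condition $|\cF|\le\lambda$ bounds each coordinate in that monomial from below by a constant times $1/\lambda$, and the estimate follows.

In particular $h$ is locally square integrable, so it is holomorphic on all of $Z_q$. Write $h=\sum h_mx^m$. For $\rho\ge1$ and some constant $C$, the region where all $\big|\log|x_a|\big|\le\rho$ lies in $\{|\cF|\le e^{C\rho}\}$. By \eqref{e:L2} and Parseval's identity,
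\[
\sum_m|h_m|^2\int_{[-\rho,\rho]^N}e^{2m\cdot s}\,ds=O(\rho^N).
\]
Hence $h_m=0$ for $m\ne0$. So at a general point of $B^\circ$ every $\sigma_i$ is a multiple of $\sigma$. As the $\sigma_i$ lie in independent summands, only one of them is nonzero.
\end{proof}

\subsection{}
Consider the direct image $D$-module $\cM=\cH^0\phi_+\mathcal O_Y$ on $B$. We pass between left and right modules using the form $du\wedge d\log q_1\wedge\dots\wedge d\log q_k$.

We need two consequences of Saito's theorem on projective direct images \cite[Th\'eor\`eme 5.3.1]{Sai}; see also \cite{Sai:K}. First, the sheaf $\phi_*K_Y$ of top forms embeds in $\cM$ as the lowest step of the Hodge filtration. Second, $\cM=\cM'\oplus\cM''$ as a filtered module, where $\cM'$ is the minimal extension of $\cV$ and $\cM''$ is supported on a proper subvariety.

Since $\phi_*K_Y$ is torsion free, it lies in $\cM'$. The module $\cM'$ is the sum of the minimal extensions of the $\cV_i$, which are simple and torsion free. By Lemma~\ref{l:one} the class $[\Omega]$ lies in one of them. As $B$ is affine, this means that
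\[
\cN=\cD\langle u,\partial_u\rangle\cdot[\Omega]
\]
is a simple module over $\cD\langle u,\partial_u\rangle$.

\begin{proof}[Proof of Proposition~\ref{p:simple}]
Put $\tau=-\partial_u$ and $\partial_\tau=u$. The corresponding direct image from the affine variety $U$ is
\[
\cM(U)=\Omega^N_{U/S}[\tau]\big/(d+\tau\,d\cF\wedge)\,\Omega^{N-1}_{U/S}[\tau],
\]
where $\theta_j$ and $\partial_\tau$ act on a form $\alpha$ by differentiating $e^{\tau\cF}\alpha$. Thus $\cH(U)=\cM(U)/(\tau-1)\cM(U)$. Restriction gives maps $\cN\to\cM(U)\to\cM(Z)$ that take $[\Omega]$ to $[\omega]$.

The class $[\omega]\in\cH(Z)$ is nonzero. Indeed its normalized period over the compact torus is
\begin{equation}\label{e:Pi}
\Pi(q)=\sum_{m\ge0}\frac1{m!}\operatorname{ct}(\cF^m),
\end{equation}
where $\operatorname{ct}$ is the constant term in $x$, and by (b) the degree zero part of $\Pi$ is $1$. So the map $\cN\to\cM(Z)$ is nonzero, hence injective.

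Let $\mathcal E=\sum r_j\theta_j-\tau\partial_\tau$. By (b) we have in $\cM(Z)$
\[
\mathcal E[\omega]=-\sum_i w_i\,\Big[\tau x_i\frac{\partial\cF}{\partial x_i}\,\omega\Big]=0 .
\]
Therefore $\mathcal E[\Omega]=0$, and $\cN$ is $\Z$-graded by the eigenvalues of $\mathcal E$, with $\tau$ of degree $-1$.

We claim that $\overline\cN=\cN/(\tau-1)\cN$ is generated over $\cD$ by each of its nonzero elements. Such an element is the image of a homogeneous $e\in\cN$, because we may multiply homogeneous components by powers of $\tau$. The operator $\tau\partial_\tau$ commutes with $\cD$ and takes $e$ into $\cD e$. So modulo $(\tau-1)\cN$ we have
\[
\tau^a\partial_\tau^m e\equiv\tau^m\partial_\tau^me\in\cD e .
\]
Since $e$ generates $\cN$, the claim follows.

The composite $\overline\cN\to\cH(U)\to\cH(Z)$ is nonzero. Hence $\overline\cN$ is simple and the composite is injective. The image of $\overline\cN$ in $\cH(U)$ is $\cD\cdot[\omega]$.
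\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mirror}]
Parts (1) and (2) follow from Theorem~\ref{t:chow} and Proposition~\ref{p:simple} with $U=\check X$. Over $S^\circ$ the map $\cG\to\cH(Z)$ is an injective map of flat vector bundles. Its dual is therefore surjective on local flat sections. Flat sections of the dual of $\cH(Z)$ are families of cycles, by Section~\ref{s:cycles}. Flat sections of the dual of $\cG$ correspond to solutions, by evaluation at $1$. This proves (3).
\end{proof}

\section{The example $Gr_2(\C^4)$}

Here the quantum differential equation is given by the operator
\[
\theta^5-2q(2\theta+1),
\]
see \cite{BCKS:Gr}. For fixed $q$ the spectrum of quantum cohomology has six points, and only four of them are critical points on the torus \cite[Section 9]{Rie:Pet}. The four critical values $4\sqrt2\,q^{1/4}$ account for four formal solutions at $q=\infty$. The fifth has the form $q^{-1/2}(1+O(q^{-1}))$ and has no exponential factor.

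The two missing points both have critical value $0$, and the two dimensions that they contribute to $\cQ$ behave differently. One is spanned by the constant flat section $\sigma_2-\sigma_{11}$. This is orthogonal to $\cG$, so it gives no scalar solution. The other gives the fifth solution. By Theorem~\ref{t:mirror} there is a cycle for it in the torus, although the torus has no critical point with value $0$.

\section{Periods and complete intersections}\label{s:CI}

\subsection{}
For the GBCKS family the series $\Pi$ of \eqref{e:Pi} is the hypergeometric series of \cite{BCKS}. We first identify it among the solutions. For Grassmannians and minuscule varieties this was done in \cite{MR,LT}.

\begin{lem}\label{l:period}
For a torus chart with positive coefficients, $\Pi=J^0$.
\end{lem}

\begin{proof}
Fix $q\in\R^k_{>0}$ and let $f=\cF(\cdot,q)$. For $t>0$ put $A(t)=\int_{\R^N_{>0}}e^{-tf}\omega$. By homogeneity $A(t)$ is the value of a fixed solution at the point $q(t)=((-t)^{r_j}q_j)_j$. So $A(t)$ is a polynomial of degree at most $N$ in $\log t$ with entire coefficients, and the coefficient of $\log^Nt$ is a constant multiple of $J^0(q(t))$.

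The Mellin transform of $A$ is $\Gamma(s)\int f^{-s}\omega$. Subdivide $\R^N_{>0}$ by a unimodular fan that refines the normal fan of the Newton polytope. Each piece is a cube $(0,1]^N$ in monomial coordinates $y$. On it $f=y^{-b}g(y)$, where all $b_a>0$ and $g$ is a polynomial that is positive on the closed cube. The integral $\int y^{sb}g^{-s}\,d\log y$ has a pole of order at most $N$ at $s=-m$, and the coefficient of $(s+m)^{-N}$ is $\operatorname{ct}(f^m)/\prod b_a$.

Since $\Gamma(s)$ has residue $(-1)^m/m!$ at $-m$, the coefficient of $\log^Nt$ in $A(t)$ is a nonzero multiple of $\Pi(q(t))$. Both $\Pi$ and $J^0$ have constant term $1$, so they agree.
\end{proof}

\subsection{}
Let $L_1,\dots,L_c$ be nef integral divisor classes with $L_1\cdots L_c\neq0$. Put
\[
I=\sum_d\prod_{a=1}^c\prod_{i=1}^{L_a\cdot d}(L_a+i)\;J_d\,q^{d+D},
\qquad
I^0=\sum_d\prod_{a=1}^c(L_a\cdot d)!\;J^0_d\,q^d .
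\]
If $c_1-\sum L_a$ is nef, then up to the mirror transformation $L_1\cdots L_c\,I$ is the push-forward to $X$ of the $J$-function of the corresponding smooth complete intersection \cite{CG}. In the Calabi--Yau case in type $A$, Lemma~\ref{l:period} shows that $I^0$ is the main period of the mirror family proposed in \cite{BCKS}.

\begin{cor}
An operator $T\in\cD$ annihilates $I^0$ if and only if it annihilates every component of $L_1\cdots L_c\,I$.
\end{cor}

\begin{proof}
The lowest degree component of $L_1\cdots L_c\,I$ is $L_1\cdots L_c\,I^0$, which gives one direction. Now suppose that $TI^0=0$. Write $T=\sum_eq^eT_e(\theta)$, a finite sum over $e\in\Z^k$, and choose an integer $m\ge L_a\cdot e$ for all $a$ and all $e$ that occur. Set
\[
T'=\sum_eq^e\,T_e(\theta)\prod_{a}\prod_{i=0}^{m-L_a\cdot e-1}(L_a\cdot\theta-i).
\]
The coefficients of $q^{d+D}$ in $T'J$ and $TI$ are related by
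\[
(T'J)_d=\prod_a\frac{\Gamma(1+L_a)}{\Gamma(1+L_a+L_a\cdot d-m)}\;(TI)_d .
\]
Taking degree zero components gives $T'J^0=0$. The annihilator of $J^0$ is a proper left ideal that contains the annihilator of $J$, and the latter is maximal by Theorem~\ref{t:mirror}(1). So $T'J=0$. Each factor in the product above is either a unit of $H$ or $L_a$ times a unit. Hence $L_1\cdots L_c\,(TI)_d=0$ for all $d$.
\end{proof}

\section{The quantum connection in type $A$}

From here on $G=SL_n$. If all $l_j$ are even, identify $\C^n$ with $\mathbb H^{n/2}$, and let $X_{\mathbb H}\subset X$ be the manifold of flags of quaternionic subspaces. It is simply connected and totally real, of real dimension $N$. Its class $\eta\in H$ has self-intersection $\pm\chi(X_{\mathbb H})\ne0$.

\begin{thm}\label{t:typeA}
Let $X=SL_n/P$.
\begin{enumerate}
\item If $k\ge2$ and some $l_j$ is odd, then $\cQ=\cG$. In particular $\cQ$ is simple.
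\item If $k\ge2$ and all $l_j$ are even, then $\eta$ is a flat section and $\cQ=\cG\oplus\C[S]\,\eta$.
\item Let $k=1$ and $l=\min(l_1,l_2)$. If $n$ is odd then $\cQ=\cG$. If $n$ is even then $\cQ$ is a sum of simple modules of ranks $\binom na-\binom n{a-2}$, where $0\le a\le l$ and $a\equiv l \bmod 2$, and $\cG$ is the summand with $a=l$.
\end{enumerate}
\end{thm}

Together with Theorem~\ref{t:mirror} this gives the following.

\begin{cor}
If $k\ge2$ and some $l_j$ is odd, or if $k=1$ and $n$ is odd, then the entire quantum connection embeds in the twisted de Rham cohomology of the GBCKS family. The GBCKS integrals then span a space of dimension $\dim H^*(X)$. \qed
\end{cor}

\begin{rem}
Take $l_1=l_2=l_3=3$. For general $q$ the equations \eqref{e:pres} below have six solutions with all $E_j\in\C[x^3]$. The divisor classes vanish at these points, so they do not generate the quantum cohomology ring. The GBCKS torus misses all six points, because $D_1$ is invertible on its critical locus by \cite[Proposition 8.3]{Rie:Pet}. Nevertheless its integrals span a space of the full dimension $1680$.
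\end{rem}

\section{Proof of Theorem~\ref{t:typeA}}

\subsection{}
We first reduce the theorem to linear algebra.

\begin{lem}\label{l:ss}
For general $q\in S$ the algebra $(H,*_q)$ is semisimple.
\end{lem}

\begin{proof}
We use the presentation recalled in \cite[Section 3.2]{Rie:Pet}. The points of the spectrum are the sequences of monic polynomials $E_1(x),\dots,E_k(x)$ of degrees $n_1,\dots,n_k$ with
\begin{equation}\label{e:pres}
E_{j+1}\equiv\pm q_jE_{j-1}\pmod{E_j},\qquad 1\le j\le k,
\end{equation}
where $E_0=1$ and $E_{k+1}=x^n$. There are as many scalar equations as unknowns. We show by induction on $k$ that for general $q$ there are $\dim H=\prod\binom{n_{j+1}}{n_j}$ distinct solutions.

Substitute $E_1(x)=\epsilon^{-n_1}\tilde E(\epsilon x)$ and $q_1=\epsilon^{-n_2}$, and if $k\ge2$ also $q_2=\epsilon^{n_1}q_2'$. The first congruence becomes $\epsilon^{n_2}E_2(y/\epsilon)\equiv\pm1$ modulo $\tilde E(y)$, and the whole system is polynomial in $\epsilon$. At $\epsilon=0$ the first congruence says that $\tilde E$ divides $y^{n_2}\mp1$, which leaves $\binom{n_2}{n_1}$ choices. For each choice the other congruences are the system for $n_2,\dots,n_k$, with first parameter $q_2'\tilde E(0)$. By induction there are $\dim H$ isolated solutions at $\epsilon=0$, and these persist for small $\epsilon$.
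\end{proof}

Let $\cA\subset\operatorname{End}(H)$ be the unital algebra generated by the cup products with the $D_j$ and by the operators $Q_d$. Let $\mu=\deg-N/2$ be the grading operator. The degree count in the next proof is a variant of the usual semistability argument for systems of Hodge bundles.

\begin{prop}\label{p:const}
The $\cD$-submodules of $\cQ$ are the modules $V\otimes\C[S]$, where $V\subset H$ is stable under $\cA$. Every such $V$ is graded, and $c_1^{N-2p}:V^p\to V^{N-p}$ is bijective for $p\le N/2$.
\end{prop}

\begin{proof}
A stable subspace gives a submodule by \eqref{e:chev}. Conversely, a submodule $\mathcal K$ is a flat subbundle. Fix $q$ as in Lemma~\ref{l:ss} and let $\kappa=c_1*_q$. The operator $\kappa$ is diagonalizable. Since the algebra is semisimple, $\mu$ has zero diagonal blocks with respect to the eigenspaces of $\kappa$, even when eigenvalues coincide \cite[Section 2.4]{GGI}. So $\mu=[\kappa,\nu]$ for some operator $\nu$.

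Pull $\mathcal K$ back along $t\mapsto(t^{r_j}q_j)_j$ and apply $t^{\deg}$. We obtain a family of subspaces $V(t)\subset H$ that is preserved by
\[
\nabla=t\partial_t+t\kappa-\mu .
\]
Extend it to $t=0$ as a subbundle. Let $w(t)=w_0+\dots+w_et^e$ be its Pl\"ucker vector, chosen to have no zeros on $\C$, with $w_e\ne0$. Operators act on exterior powers as derivations. Then $\nabla w=(a_0+a_1t)w$ for some constants $a_0,a_1$.

At $t=0$ this says that $V(0)$ is graded and that $a_0=-\tr(\mu|V(0))$. We claim that $V(0)$ is stable under cup product with $c_1$. Let $v\in V(0)$ have degree $p$, and extend it to a local section $v+v_1t+\cdots$. Applying $\nabla+p-N/2$ gives a section that vanishes at $0$. Dividing it by $t$ shows that
\[
(1+p-\deg)v_1+\kappa v\in V(0).
\]
The component of this vector in degree $p+1$ is $c_1v$, which proves the claim. The hard Lefschetz theorem now gives $\dim V(0)^p\le\dim V(0)^{N-p}$ for $p\le N/2$. Hence $a_0\le0$, with equality only if all these dimensions agree.

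The coefficients of $t^{e+1}$ and $t^e$ give $\kappa w_e=a_1w_e$ and, with $w_{-1}=0$,
\[
(e-a_0)w_e=\mu w_e-(\kappa-a_1)w_{e-1}=(\kappa-a_1)(\nu w_e-w_{e-1}).
\]
This vector is in both the kernel and the image of $\kappa-a_1$, so it is zero. Therefore $0\le e=a_0\le0$. Thus $V(t)$ is constant, and the fiber $\mathcal K_q=V(1)$ is graded and has the stated Lefschetz property.

This holds for general $q$, so $\mathcal K$ is a graded subbundle. Let $s$ be a section of $\mathcal K$ of degree $p$. Since $c_1\cdot d\ge2$ for $d\neq0$, the component of $\theta_js+D_j*s$ in degree $p$ is $\theta_js$. So $\mathcal K$ is preserved by the trivial connection, and $\mathcal K=V\otimes\C[S]$. By \eqref{e:chev} the subspace $V$ is stable under $\cA$.
\end{proof}

Put $H_0=\cA\cdot1$. Then $\cG=H_0\otimes\C[S]$, and $H_0$ is a simple $\cA$-module by Theorem~\ref{t:mirror}. It is defined over $\R$ and has a Lefschetz decomposition, so the Poincar\'e pairing is nondegenerate on it by the Hodge--Riemann relations. We obtain a decomposition of graded $\cA$-modules
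\[
H=H_0\oplus H_1,\qquad H_1=H_0^\perp ,
\]
and it remains to compute $H_1$.

\subsection{}\label{s:relative}
Let $p^{(j)}_r$ be the $r$-th power sum of the Chern roots of $(F_j/F_{j-1})^*$. Fix $j\le k$, and put $l=l_j$ and $m=l_j+l_{j+1}$. Forgetting $F_j$ makes $X$ a bundle with fiber $Gr_l(\C^m)$. Let $R$ be the cohomology ring of the base, and let
\[
M=R[x]\Big/\prod_{a=1}^m(x-\xi_a),
\]
where the $\xi_a$ are the Chern roots of $(F_{j+1}/F_{j-1})^*$. Then $H=\bigwedge^l_RM$, and multiplication by $p^{(j)}_r$ is the derivation induced by $x^r$ \cite{LaTh}.

Let $\varepsilon:M\to R\subset M$ send an element to its coefficient of $x^{m-1}$. Curves of degree $e_j$ are lines in the fibers. So the equivariant quantum Pieri rule \cite{Mih} says that $Q_{e_j}$ is, up to sign, the derivation induced by $\varepsilon$. The traceless element $\bar x=x-\frac1m\sum\xi_a$ acts as the divisor
\[
\delta_j=\tfrac1m\big(l_{j+1}\,p_1^{(j)}-l_j\,p_1^{(j+1)}\big).
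\]
The classes $\delta_1,\dots,\delta_k$ span the space of divisors.

Let $\fs\subset\mathfrak{sl}_m$ be the Lie algebra generated by $x$ and $\varepsilon$ acting on $\C[x]/(x^m)$. It acts irreducibly, so it is semisimple, and it contains a regular nilpotent. By Dynkin's classification (see \cite[Section 13]{FG}) it is one of $\mathfrak{sl}_2$, $\mathfrak g_2$, $\mathfrak{so}_m$, $\mathfrak{sp}_m$, $\mathfrak{sl}_m$. Since $\varepsilon$ has rank one, it is one of the last two. For $m$ even both generators preserve the symplectic form $\varepsilon(b(x)b'(-x))$. Thus $\fs=\mathfrak{sl}_m$ for $m$ odd and $\fs=\mathfrak{sp}_m$ for $m$ even.

For $m$ odd, $\bigwedge^l\C^m$ is an irreducible $\fs$-module, which we call $\Lambda_l$. For $m$ even,
\[
{\bigwedge}^l\C^m=\bigoplus_a\Lambda_a,\qquad 0\le a\le\min(l,m-l),\quad a\equiv l \bmod 2,
\]
where $\Lambda_a$ is the $a$-th fundamental representation and $\Lambda_0$ is trivial. For even $m\ge4$ we have an orthogonal decomposition $\mathfrak{sl}_m=\fs\oplus\fp$ with $\fp\cong\Lambda_2$.

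If $k=1$ then $R=\C$ and $\cA$ is generated by $\fs$. The class $1$ is an extreme weight vector, so it lies in the summand with the largest index $a$. This proves part (3) of the theorem.

In general write the characteristic polynomial of $\bar x$ as $y^m+a_2y^{m-2}+\dots+a_m$, with $a_r\in R$.

\begin{lem}\label{l:current}
There is a graded $R$-linear identification $M=R\otimes\C^m$ under which $1\otimes\fs$ and $a_2\otimes\fs$ lie in the complex Lie algebra generated by $\bar x$ and $\varepsilon$. If $m\ge4$ is even, then so does $a_3\otimes\fp$.
\end{lem}

\begin{proof}
It suffices to treat the case where $R$ is the polynomial ring in $a_2,\dots,a_m$, truncated in a high degree. The Lie algebra $\mathfrak L$ generated by $\bar x$ and $\varepsilon$ is then finite dimensional and graded. Reduction modulo the ideal $R_+$ of positive degree elements maps it onto $\fs$ with nilpotent kernel. By \cite{Mos} it has a graded Levi subalgebra, which we identify with $\fs$. A graded $\fs$-stable complement to $R_+M$ gives an identification $M=R\otimes\C^m$ under which $\fs$ acts as $1\otimes\fs$.

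The grading of $\fs$ is inner. By Schur's lemma $\fs$ therefore contains the degree operator of $\C^m$, up to an additive scalar. So $\mathfrak L$ is also graded by the degree in $R$, and it contains each homogeneous term of
\[
\bar x=1\otimes x_0+a_2\otimes y_2+a_3\otimes y_3+\cdots .
\]
The identities $\tr\bar x^2=-2a_2$ and, for $m\ge3$, $\tr\bar x^3=-3a_3$ give $\tr(x_0y_2)\neq0$ and $\tr(x_0^2y_3)\neq0$. Now $x_0\in\fs$, and $x_0^2\in\fp$ for even $m\geq4$. So $y_2$ has a nonzero component in $\fs$, and in the even case $y_3$ has a nonzero component in $\fp$. The lemma follows on applying $\operatorname{ad}\fs$, since $\fs$ and $\fp$ are nonisomorphic irreducible modules.
\end{proof}

Thus $H=R\otimes\bigwedge^l\C^m$, and we write $\fs_j\subset\cA$ for the image of $1\otimes\fs$. Consider the condition
\begin{equation}\tag{$*_j$}
\fs_jH_1=0 .
\end{equation}
If it holds and $H_1\neq0$, then $l_j$ and $l_{j+1}$ are even and $H_1\subset R\otimes\Lambda_0$. In that case $R\otimes\mathfrak{sl}_m$ maps $H_1$ into $R\otimes\Lambda_2$, which meets $H_1$ trivially. It follows that $(*_j)$ is equivalent to
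\[
\delta_jH_1=Q_{e_j}H_1=0 .
\]
In particular it does not depend on our choices. Passing to dual flags reverses the sequence $l_1,\dots,l_{k+1}$ and exchanges $(*_j)$ with $(*_{k+1-j})$.

\subsection{}
We need two more lemmas.

\begin{lem}\label{l:rigid}
Let $n\ge3$. Then $H^*(Gr_m(\C^n))$ is not the direct sum of two nonzero graded subspaces that are both stable under multiplication by the power sums $p_1$ and $p_2$.
\end{lem}

\begin{proof}
The cohomology is $\bigwedge^m(\C[x]/(x^n))$, with $p_r$ acting as $x^r$. Graded summands stable under $p_1$ satisfy hard Lefschetz, so they are stable under the principal $\mathfrak{sl}_2$-triple $(x,h,f)$ in $\mathfrak{sl}_n$. We have $[[f,x^r],x^2]=-4r\,x^{r+1}$, and $x,\dots,x^{n-1}$ generate $\mathfrak{sl}_n$ as a module over this triple. So the summands are stable under $\mathfrak{sl}_n$, which acts irreducibly.
\end{proof}

\begin{lem}\label{l:eta}
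If all $l_j$ are even, then $\eta$ is annihilated by all $D_j$ and all $Q_d$. Hence $\eta$ is flat and lies in $H_1$.
\end{lem}

\begin{proof}
Since $H^2(X_{\mathbb H})=0$ we have $D_j\eta=0$. By the quantum Chevalley formula \cite{FW}, $Q_d=0$ unless $d=e_a+\dots+e_b$ for some $a\le b$. Fix such a degree.

Let $O\subset X\times X$ consist of the pairs $(F,gF)$, where $g=1+v\otimes\psi$ is invertible and $gF_j\ne F_j$ exactly for $a\le j\le b$. Here $v$ is a vector and $\psi$ a linear form. The condition says that $\psi(F_j)\ne0$ exactly for $j\ge a$, and that $v\notin F_j$ exactly for $j\le b$. This determines every $\dim(F_i\cap gF_j)$, so $O$ is a single $G$-orbit.

Given $F$, the flag $gF$ is specified by the hyperplane $F_b\cap\ker\psi$ of $F_b$, which contains $F_{a-1}$, and by the line $gF_a/(F_a\cap\ker\psi)$ in $F_{b+1}/(F_a\cap\ker\psi)$. So
\[
\dim O=N+(n_b-n_{a-1}-1)+(n_{b+1}-n_a)=N+c_1\cdot d-1 .
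\]
The orbit contains a pair of coordinate flags that differ by a transposition, and these lie on a rational curve of degree $d$. The space $\overline M_{0,2}(X,d)$ is irreducible \cite{KP} of the same dimension as $O$, so its image is $\overline O$. Therefore $Q_d\eta$ is a multiple of the push-forward of the cycle $\overline O\cap(X_{\mathbb H}\times X)$ under the second projection. To show that it vanishes, it suffices to show that the fibers of the semialgebraic map $O\cap(X_{\mathbb H}\times X)\to X$ have no isolated points.

Let $F\in X_{\mathbb H}$ and $(F,gF)\in O$. Let $K$ be the largest quaternionic subspace of $\ker\psi$, which has complex codimension $2$. For each complex hyperplane $W\supset K$ there is a unique $\mathbb H$-linear map $h_W$ that agrees with $g$ on $W$. For $W=\ker\psi$ it is the identity. Take $W$ close to $\ker\psi$ but different from it. Then $h_W$ is invertible, and $h_W-1$ has kernel $K$ and image $\mathbb Hv$.

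Consequently $h_WF_j=F_j=gF_j$ for $j<a$ and for $j>b$, while $h_WF_a\ne F_a$. For $a\le j\le b$ we have $h_WF_j\ne gF_j$ by continuity. Since $gh_W^{-1}$ fixes a hyperplane pointwise, $(h_WF,gF)$ lies in $O$. It is a nearby, distinct point of the same fiber. So $Q_d\eta=0$.

Finally $\eta$ is orthogonal to $1$, and hence to $\cA\cdot1$ by self-adjointness.
\end{proof}

\subsection{}
We can now finish the argument.

\begin{proof}[Proof of Theorem~\ref{t:typeA}]
We prove (1) and (2) by induction on $k\geq2$. The first task is to establish $(*_j)$ for every $j$. By duality it is enough to do so for $j<k$. Let $\pi:X\to Gr_{n_k}(\C^n)$ be the projection and let $R$ be the cohomology ring of this Grassmannian, so that $D_k=p_1$.

\medskip
\noindent\emph{Case 1: $k=2$.}
Apply Section~\ref{s:relative} with $j=1$ and $m=n_2$. The isotypic components for $\fs_1$ give
\[
H_0=\bigoplus_aR'_a\otimes\Lambda_a,\qquad H_1=\bigoplus_aR''_a\otimes\Lambda_a,\qquad R=R_a'\oplus R_a''.
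\]
The subspaces $R'_a$ and $R''_a$ are graded and stable under $p_1$. For $a\ne0$ they are also stable under $a_2=-\frac12(p_2-p_1^2/m)$, by Lemma~\ref{l:current}. So by Lemma~\ref{l:rigid}, each $R'_a$ with $a\neq0$ is $0$ or $R$. Since $1\in H_0$, we have $R'_a=R$ for the largest index $a$.

Suppose that there is more than one nonzero index, so that $m$ is even and at least $6$. The space $\fp$ maps $\Lambda_a$ into $\Lambda_{a-2}\oplus\Lambda_a\oplus\Lambda_{a+2}$. For $a\ge2$ the component in $\Lambda_{a-2}$ is nonzero, because $\bigwedge^l\C^m$ is irreducible under $\mathfrak{sl}_m$. By Lemma~\ref{l:current} we get $a_3R'_a\subset R'_{a-2}$.

Moreover $a_3\ne0$. Indeed on $Gr_m(\C^{m+1})=\mathbb P^m$ we have $p_r=-y^r$ for a generator $y$ of the cohomology, and
\[
3a_3=-p_3+\tfrac3mp_1p_2-\tfrac2{m^2}p_1^3=\big(1+\tfrac3m+\tfrac2{m^2}\big)y^3\neq0 .
\]
By descending induction $R'_a=R$ for all $a\ne0$. This is $(*_1)$.

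\medskip
\noindent\emph{Case 2: $k\ge3$.}
Let $X'$ be the fiber of $\pi$ and $N'$ its dimension. Let $\cA'\subset\cA$ be generated by the divisors and by the $Q_d$ with $d_k=0$. Curves of these degrees lie in the fibers. So $\cA'$ acts $R$-linearly on the free $R$-module $H$, and it induces the algebra $\cA(X')$ on $H/R_+H=H^*(X')$. By induction $H^*(X')$ is the sum of the simple module $H_0(X')$ and of at most one trivial module. These are then the only composition factors of $H$ over $\cA'$.

By the density theorem $\cA(X')$ contains every endomorphism of $H_0(X')$, extended by zero. In particular it contains the map $\alpha\mapsto(\int_{X'}\alpha)\cdot1$. Lift this to a homogeneous element of $\cA'$. An $R$-linear operator of degree $-N'$ is determined by its reduction modulo $R_+$, so the lift is $\pi^*\pi_*$. Hence its image splits as
\[
R=(R\cap H_0)\oplus(R\cap H_1).
\]

Both summands are graded and stable under $p_1$. They are also stable under the operator $\pi^*\pi_*\delta^{N'+2}$, where $\delta$ is the relative anticanonical class. On $R$ this operator is multiplication by $\pi_*(\delta^{N'+2})$. That is a characteristic class of the projective bundle $\mathbb P(F_k)$, so it is a multiple of $p_2-p_1^2/n_k$. The multiple is nonzero. Indeed, up to a nonzero factor, the corresponding quadratic form on $\mathfrak{su}(n_k)$ is the integral over $X'$ of the square of the Hamiltonian function.

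Lemma~\ref{l:rigid} now gives $R\cap H_1=0$, that is, $\pi^*\pi_*H_1=0$. So $H_0(X')$ is not a composition factor of $H_1$, and all of its composition factors over $\cA'$ are trivial. For $j<k$ the semisimple Lie algebra $\fs_j$ lies in $\cA'$. It therefore acts trivially on $H_1$, which is $(*_j)$.

\medskip
We now have $(*_j)$ for all $j$. If some $l_j$ is odd this forces $H_1=0$, and (1) follows.

Suppose that all $l_j$ are even. Every $\delta_j$, and hence every divisor, annihilates $H_1$. By Proposition~\ref{p:const}, $H_1$ is concentrated in degree $N/2$.

Fix $j\le k$ and return to the notation of Section~\ref{s:relative}. Write $H_1=R''\otimes\Lambda_0$, and let $\mathfrak a\subset R$ be the annihilator of $R''$. The annihilator of $\Lambda_0$ in $\mathfrak{gl}_m$ is exactly $\mathfrak{sp}_m$. So the annihilator of $H_1$ in $R\otimes\mathfrak{gl}_m$ is
\[
R\otimes\mathfrak{sp}_m+\mathfrak a\otimes\mathfrak{gl}_m .
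\]
This set contains $x$, which acts as a divisor, and it is closed under taking odd powers. Therefore $p_r^{(j)}H_1=0$ for all odd $r$. The same holds for $j=k+1$, since $\sum_jp_r^{(j)}=0$.

Thus $H_1$ is orthogonal to the ideal generated by the odd Chern classes of the bundles $F_j/F_{j-1}$. By Borel's presentation, the quotient of $H$ by this ideal is the cohomology of the flag variety with block sizes $l_j/2$, with all degrees doubled. Its part of degree $N/2$ is its top part and is one-dimensional. So $\dim H_1\le1$, and $H_1=\C\eta$ by Lemma~\ref{l:eta}. This proves (2).
\end{proof}

\end{document}
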